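\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Poisson statistics for ergodic measures]{Poisson statistics for powers of typical points of ergodic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11K06, 28A80, 37A44}

\begin{abstract}
Let $\mu$ be an ergodic measure of positive entropy on a self-conformal subset of $(1,\infty)$ without overlaps. We prove that for $\mu$ almost every $\alpha$ the sequence $(\alpha^n)_{n=1}^\infty$ has Poissonian local statistics modulo one. In particular its gaps are exponentially distributed. The same holds for $(\alpha^{n^k})_{n=1}^\infty$ and for a general class of sequences of polynomials. No mixing, product structure or Fourier decay is assumed. We also prove that these sequences have Poissonian correlations of all orders almost everywhere on any translate of an Ahlfors regular measure, apart from a set of translates of Hausdorff dimension zero.
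\end{abstract}

\keywords{Uniform distribution, Poisson statistics, ergodic measures, entropy.}
\maketitle

\section{Introduction}

Once a sequence is known to be uniformly distributed modulo one, it is natural to compare it with a random sequence at the scale of the mean spacing. We say that $(x_n)_{n=1}^\infty$ has \emph{Poissonian local statistics} if, for $y$ chosen uniformly from $[0,1]$, the point process
\[
\{N(x_n-y+j):1\le n\le N,\ j\in\Z\}
\]
converges in distribution to the Poisson process of intensity one. This determines the distribution of the gaps $g_1,\dots,g_N$ between the first $N$ points on the circle. Indeed, convergence of the void probabilities says that $N^{-1}\sum_i(Ng_i-s)_+\to e^{-s}$. These functions of $s$ are convex, so we may differentiate to obtain
\[
\lim_{N\to\infty}\frac{\#\{i\le N:Ng_i>s\}}{N}=e^{-s}\qquad(s>0).
\]
We say that $(x_n)$ has \emph{Poissonian correlations of all orders} if the factorial moment measures of the above process also converge to those of the Poisson process. At order two this is the property of having Poissonian pair correlations. Interest in these notions comes largely from the Berry--Tabor conjecture, see \cite{RSZ,LRT}.

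Koksma \cite{Koks} proved that $(\alpha^n)_{n=1}^\infty$ is uniformly distributed modulo one for Lebesgue almost every $\alpha>1$. Baker \cite{Bak1} obtained Poissonian pair correlations almost everywhere for a class of sequences of polynomials, including $(\alpha^{n^k})_{n=1}^\infty$ for $k\ge2$. Aistleitner and Baker \cite{AB} treated $k=1$. With Technau and Yesha they went on to prove the following.

\begin{theorem}[\cite{ABTY}]\label{ABTY}
For Lebesgue almost every $\alpha>1$ the sequence $(\alpha^n)_{n=1}^\infty$ has Poissonian correlations of all orders.
\end{theorem}

Lebesgue measure cannot be replaced here by an arbitrary measure of positive dimension, since the exceptional set in Koksma's theorem has Hausdorff dimension one \cite{Pol}. Baker \cite{Bak2} proposed that it can be replaced by any non-atomic self-similar measure. Algom, Chang, Wu and Wu \cite{ACWW} extended Theorem \ref{ABTY} to these measures, and theirs is the closest result to ours. It rests on a power saving for oscillatory integrals, as does the related work \cite{BB}.

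In the theory of normal numbers such estimates turn out to be unnecessary. Host \cite{Host} proved that almost every point of a $\times3$-invariant ergodic measure of positive entropy is normal in base $2$, and Hochman and Shmerkin \cite{HS} extended this principle to many other settings. This suggests a question.

\begin{question}\label{question}
Does positive entropy alone force the powers of a typical point of an ergodic measure to have Poissonian local statistics?
\end{question}

The difficulty is that the conclusion concerns the scale $1/N$, whereas ergodicity provides no rate of convergence. In this paper we answer Question \ref{question} in the affirmative.

Let $[a,b]\subset(1,\infty)$, and let $\{\varphi_i\}_{i\in\mathcal A}$ be a finite family of $C^2$ maps $[a,b]\to[a,b]$ with $0<|\varphi_i'|<1$, whose images have disjoint interiors. For a word $u=u_1\cdots u_q$ write $\varphi_u=\varphi_{u_1}\circ\dots\circ\varphi_{u_q}$. Let $\pi(\omega)=\lim_q\varphi_{\omega_1\cdots\omega_q}(a)$ be the coding map, and let $\sigma$ be the shift on $\mathcal A^{\mathbb N}$.

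We call a sequence of real polynomials $(f_n)_{n=1}^\infty$ \emph{admissible} if it has the following properties, where $d_n=\deg f_n$ and $f_0=0$. They are modelled on the hypotheses in \cite{Bak1}.
\begin{enumerate}
\item The sequence $(d_n)$ is strictly increasing, and $d_n$ is a polynomial in $n$.
\item For each $[a,b]\subset(1,\infty)$ there is $C>1$ such that for all large $n$, all $0\le m<n$ and all $\alpha\in[a,b]$, the polynomial $F=f_n-f_m$ satisfies
\begin{equation}\label{admissible}
C^{-1}d_n\alpha^{d_n}\le|F'(\alpha)|\le Cd_n\alpha^{d_n},
\qquad
\left|\frac{F''(\alpha)}{F'(\alpha)}-\frac{d_n}{\alpha}\right|\le C.
\end{equation}
\end{enumerate}
Our main result is the following.

\begin{theorem}\label{Main}
Let $\nu$ be a $\sigma$-invariant ergodic probability measure of positive entropy, let $\mu=\pi_*\nu$, and let $(f_n)_{n=1}^\infty$ be admissible. Then for $\mu$ almost every $\alpha$ the sequence $(f_n(\alpha))_{n=1}^\infty$ has Poissonian local statistics.

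Suppose in addition that there is $\lambda<1$ with $\nu([ui])\le\lambda\nu([u])$ for all words $u$ and letters $i$. Then for $\mu$ almost every $\alpha$ the sequence has Poissonian correlations of all orders.
\end{theorem}

The additional hypothesis holds for the Gibbs measure of any H\"older potential on the full shift with at least two letters.

Condition \eqref{admissible} holds whenever the differences $f_n-f_m$ are monic with coefficients in $[0,1]$. To see the second inequality, note that $\alpha F''/F'$ is then an average of the numbers $j-1$, $j\le d_n$, with weights $O(\alpha^{j-d_n})$. Taking affine maps $\varphi_i$ on $[t,t+1]$, we obtain the following special case of Theorem \ref{Main}.

\begin{theorem}\label{example}
Let $p\ge2$ be an integer, let $\mu$ be a $\times p$-invariant ergodic measure on $[0,1]$ of positive entropy, and let $t>1$. For $\mu$ almost every $x$, the number $\alpha=t+x$ has the following property. For every $k\ge1$ the sequences $(\alpha^{n^k})_{n=1}^\infty$ and $(1+\alpha+\dots+\alpha^{n^k})_{n=1}^\infty$ have Poissonian local statistics and exponentially distributed gaps.
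\end{theorem}

The method also applies to measures with no invariance. A compactly supported probability measure $\mu$ on $\R$ is \emph{Ahlfors regular} if, for some $s>0$, we have $\mu(B(x,r))\asymp r^s$ for all $x\in\operatorname{supp}\mu$ and $0<r\le1$.

\begin{theorem}\label{translates}
Let $\mu$ be Ahlfors regular and let $(f_n)_{n=1}^\infty$ be admissible. There is a set $Z\subset\R$ of Hausdorff dimension zero with the following property. If $t\notin Z$ and $t+\operatorname{supp}\mu\subset(1,\infty)$, then for $\mu$ almost every $x$ the sequence $(f_n(t+x))_{n=1}^\infty$ has Poissonian correlations of all orders.
\end{theorem}

We do not prove that the correlation functions converge for every ergodic measure of positive entropy. Our argument leaves $o(N)$ terms uncontrolled. These cannot affect the local statistics, but they might cluster. The method also requires exponential growth, and says nothing about sequences such as $(\alpha n^2)$.

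To prove Theorem \ref{Main} we write $\alpha=\varphi_u(z)$ and give the two parts different roles. The digits of $z$ randomise the terms one after another, unless a derivative of $f_n\circ\varphi_u$ falls into a small set of frequencies determined by $z$. Two such resonances nearly determine $\alpha$. Positive entropy leaves too many choices of $u$, given $z$, for this to be likely.

Varying the initial digits while keeping the later ones fixed is an idea of Host \cite{Host}. Using nonlinearity to avoid a small set of frequencies goes back to Kaufman \cite{Kau}, and martingales were applied to $(\alpha^n)$ in \cite{AB}. Lemma \ref{flattening} below is a variant of the flattening theorems of Rossi and Shmerkin \cite{RS} and Khalil \cite{Kha}. Our proof of it uses repeated convolution in the manner of \cite{LMP,Hoc}.

\medskip
\noindent\textbf{Notation.} We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ for a constant $C$. The distance from $x$ to the nearest integer is $\|x\|$, and $\widehat\tau(\xi)=\int e^{-2\pi i\xi x}\,d\tau(x)$. A \emph{test function} is a compactly supported Lipschitz function $\psi:\R\to[0,1]$. We put $\psi_N(x)=\sum_{j\in\Z}\psi(N(x+j))$ and
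\[
\Lambda_N(\psi,\alpha)=\int_0^1\prod_{n\le N}\bigl(1-\psi_N(f_n(\alpha)-y)\bigr)\,dy .
\]
For large $N$ this is the generating functional of our point process. Thus Poissonian local statistics amounts to $\Lambda_N(\psi,\alpha)\to\exp(-\int\psi)$ for every test function. Since $|\Lambda_N(\psi,\alpha)-\Lambda_N(\tilde\psi,\alpha)|\le\|\psi-\tilde\psi\|_1$, countably many test functions suffice. For the same reason it suffices to prove convergence along a sequence $(N_j)$ with $N_{j+1}/N_j\to1$.

\section{Proof of Theorem \ref{Main}}

Fix a Schwartz probability density $w$ which is positive on $[-1,1]$, and whose Fourier transform is non-negative and supported in $[-1/10,1/10]$. Write $w_y(x)=y^{-1}w(x/y)$.

\begin{lemma}\label{convolution}
For each $B>1$ there is $r\in\mathbb N$ with the following property. Let $\tau$ be a mixture of laws of sums of $2r$ independent random variables, each of which takes values in an interval of length one and has variance at least $B^{-2}/4$. Then $\|\tau*w\|_\infty\le2\|\tau*w_B\|_\infty$.
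\end{lemma}

\begin{proof}
Constants in this proof depend on $B$. Suppose first that $\tau$ is the law of one such sum and that the summands have mean zero. For $|\xi|\le1/10$, the Fourier transform $\chi$ of each summand satisfies $|\chi(\xi)|\le e^{-c\xi^2}$, $\chi'(\xi)\ll|\xi|$ and $\chi''(\xi)\ll1$. So in this range
\[
\widehat\tau^{(j)}(\xi)\ll r^{j/2}e^{-cr\xi^2/2}\qquad(j=0,1,2).
\]
The function $\widehat w-\widehat{w_B}$ is supported in this range and vanishes at zero. Hence $\widehat\tau(\widehat w-\widehat{w_B})$ has $L^1$ norm $O(1/r)$, and its second derivative has $L^1$ norm $O(1)$. It follows that
\[
|\tau*w-\tau*w_B|\ll g,\qquad\text{where } g(x)=\frac1{r+x^2}.
\]
At least half of the mass of $\tau*w_B$ lies within $O(\sqrt r)$ of the origin, so $g\ll\tau*w_B*g$. Therefore
\[
\tau*w\le\tau*w_B+C\,\tau*w_B*g .
\]
This inequality is preserved under translations and mixtures of $\tau$. Since $\|g\|_1=\pi/\sqrt r$, the lemma follows on taking $r$ large.
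\end{proof}

The next two results hold in an abstract setting. We are given a real random variable $z$ and a refining sequence of finite partitions $(\cP_t)_{t=0}^\infty$ of the underlying probability space, such that $z$ varies by at most $e^{-t}$ on each atom of $\cP_t$. Null atoms are discarded. Given $\kappa\in(0,1)$ and $M\in\mathbb N$, we call $Q\in\cP_t$ \emph{concentrated} if
\[
\PP(z\in J\mid Q)>\kappa\quad\text{for some interval $J$ of length }3e^{-t-M}.
\]
At a sample point of such an atom we also say that the time $t$ is concentrated. Given $\ell\in\mathbb N$, put $L=\lceil3\ell/M\rceil$. Let $\beta_s$ be the proportion of the times $s+iM$, $0\le i<L$, that are concentrated.

\begin{lemma}\label{flattening}
For each $\varepsilon\in(0,1)$ there are $\kappa$ and $M_0$ such that for every $M\ge M_0$ there are $\gamma>0$ and $\ell_0$ with the following property. If $\ell\ge\ell_0$ and $Q\in\cP_s$, then the law of $z$ given $Q$ is a sum of two positive measures $\tau_Q+\tau_Q'$ such that:
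\begin{enumerate}
\item the mass of $\tau_Q'$ is at most $40\varepsilon^{-1}\E(\beta_s\mid Q)+e^{-\gamma\ell}$;
\item the set
\[
\mathcal S_Q=\{\xi\in[e^\ell,e^{2\ell}]:|\widehat{\tau_Q}(e^s\xi)|\ge e^{-\gamma\ell}\}
\]
can be covered by $e^{\varepsilon\ell}$ intervals of length one.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=\varepsilon/20$, $\kappa=4^{-2/\eta}$ and $B=e^M$. The atoms of $\cP_{s+iM}$ inside $Q$, for $0\le i\le L$, form a tree with levels indexed by $i$. We call two atoms at level $i$ \emph{separated} if the ranges of $z$ on them are at distance at least $e^{-s-iM}$. For $I\subset\{0,\dots,L-1\}$, an \emph{$I$-tree} is a subtree reaching level $L$ in which each vertex at a level in $I$ has exactly two children, which are separated, and each vertex at any other level below $L$ has exactly one child. An $I$-tree rooted at $Q$ is \emph{rich} if $|I|\ge(1-\eta)L$. To a rich tree we associate the measure obtained by averaging, with equal weights, the laws of $z$ given each of its leaves.

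\medskip
\noindent\textbf{Sets containing no rich tree.}
We adapt Pajor's proof of the Sauer--Shelah lemma \cite{Paj}. Let $U$ be a union of atoms at level $L$. For a vertex $R$ at level $i$, let $\mathcal I(R)$ consist of those $I\subset\{i,\dots,L-1\}$ for which some $I$-tree rooted at $R$ has all its leaves in $U$. Let $c_i$ be the number of concentrated times $s+jM$ with $i\le j<L$. We claim that
\begin{equation}\label{tree}
\E(1_U\kappa^{c_i}\mid R)\le\sum_{I\in\mathcal I(R)}\kappa^{L-i-|I|}.
\end{equation}
This is clear for $i=L$. If it holds at level $i+1$, then the left hand side is at most $\sum_I\kappa^{L-i-1-|I|}p_I$. Here $p_I$ is the conditional probability of the union of the children $R'$ with $I\in\mathcal I(R')$, multiplied by $\kappa$ if $R$ is concentrated.

Suppose $p_I>0$. If two of these children are separated, then $I\cup\{i\}\in\mathcal I(R)$ and we use $p_I\le1$. Otherwise their ranges lie in one interval of length $3e^{-s-(i+1)M}$. Then $p_I\le\kappa$, and $I\in\mathcal I(R)$. Different sets $I$ give different elements of $\mathcal I(R)$, so \eqref{tree} follows.

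If no rich tree has all its leaves in $U$, then \eqref{tree} gives $\E(1_U\kappa^{L\beta_s}\mid Q)\le2^L\kappa^{\eta L}$. Hence
\begin{equation}\label{remainder}
\PP(U\mid Q)\le\PP(\beta_s>\eta/2\mid Q)+2^L\kappa^{\eta L/2}\le2\eta^{-1}\E(\beta_s\mid Q)+2^{-L}.
\end{equation}

Now give each leaf its conditional probability as a weight. While the leaves of positive weight include those of a rich tree, subtract the least weight on that tree from each of its leaves. This process terminates. It expresses the law of $z$ as $\tau_Q+\tau_Q'$, where $\tau_Q$ is a combination of measures of rich trees with non-negative coefficients of sum at most one, and the mass of $\tau_Q'$ is bounded by \eqref{remainder}. This proves (1) for small $\gamma$.

\medskip
\noindent\textbf{The measure of a rich tree.}
Let $\tau$ be the measure of a rich $I$-tree and let $r$ be as in Lemma \ref{convolution}. Let $\zeta$ be the law of $e^s\sum_{j\le r}(z_j-z_j')$, where the $z_j,z_j'$ are independent with law $\tau$. Put $K_i=\|\zeta*w_{B^{-i}}\|_\infty$, so that $K_0\ll1$.

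Every interval of length $B^{-i}$ has $\zeta$-measure $O(K_iB^{-i})$. Therefore $K_{i+1}\le CBK_i$ with $C$ absolute. If $i+1\in I$ we can do better. Condition on the vertices at level $i+1$ through which the $2r$ samples pass, and rescale by $B^{i+1}$. Each summand then lies in an interval of length one and has variance at least $B^{-2}/4$, so Lemma \ref{convolution} gives $K_{i+1}\le2K_i$. Thus, for $M\ge M_0$ and large $\ell$,
\[
K_L\ll2^L(CB)^{\eta L+1}\le e^{\varepsilon\ell/3}.
\]
We have $B^L\ge e^{3\ell}$ and $\widehat w\ge0$. Evaluating $\zeta*w_{B^{-L}}$ at zero therefore gives
\[
\int_{|\xi|\le2e^{2\ell}}|\widehat\tau(e^s\xi)|^{2r}\,d\xi\ll e^{\varepsilon\ell/3}.
\]
By convexity the same bound holds for $\tau_Q$. The function $\xi\mapsto|\widehat{\tau_Q}(e^s\xi)|$ is $2\pi$-Lipschitz. So a $1$-separated subset of $\mathcal S_Q$ has $O_r(e^{\varepsilon\ell/3+(2r+1)\gamma\ell})$ elements. This proves (2) for small $\gamma$.
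\end{proof}

The following proposition is our main tool. The important point is that the exceptional set $\cE$ does not depend on the map $\varphi$.

\begin{proposition}\label{main prop}
Fix an admissible sequence $(f_n)$, an interval $[a,b]\subset(1,\infty)$, a test function $\psi$, and $A\ge1$, $k\in\mathbb N$, $\varepsilon\in(0,1)$. Let $\kappa$ and $M\ge M_0$ be as in Lemma \ref{flattening}. Let $N$ be large in terms of these data, and let $\log^2N\le\ell\le N^{1/10}$.

There is a random set $\cE$, a union of at most $e^{3\varepsilon\ell}$ intervals of length $e^{-\ell}$, with the following property. Let $\varphi$ be any $C^2$ map from an interval containing the range of $z$ into $[a,b]$, such that
\[
e^{-\ell}\le|\varphi'|\le1,\qquad|\varphi''|\le A|\varphi'|,
\]
and put $\alpha=\varphi(z)$. Then, outside an event of probability at most $\ell^{-\ell/2}$, either $\alpha\in\cE$ or both of the following hold.
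\begin{enumerate}
\item We have $\Lambda_N(\psi,\alpha)=\exp(-\int\psi)+O(\beta+N^{-1/10})$, where
\[
\beta=\frac1{N\ell}\sum_{n\le N}\#\{\text{concentrated }t:|t-d_n\log\alpha|\le3\ell\}.
\]
\item If no atom is concentrated and $\ell=\lceil\log^2N\rceil$, then
\[
\int_0^1\#\{n\le N:\|f_n(\alpha)-y\|\le1/N\}^k\,dy\ll1.
\]
\end{enumerate}
The implied constants do not depend on $M$, on $\varphi$, or on the probability space.
\end{proposition}

\begin{proof}
Note that $e^{-c\ell}$ is eventually smaller than any fixed power of $1/N$, for each $c>0$. For each atom $Q$ fix a value $z_Q$ taken by $z$ on $Q$, and a decomposition as in Lemma \ref{flattening}. Write $x_n=f_n(\alpha)$ and $F_{n,m}=(f_n-f_m)\circ\varphi$. By \eqref{admissible},
\begin{equation}\label{distortion}
|F_{n,m}'|\asymp|F_{n,0}'|,\qquad F_{n,m}''\ll d_n|F_{n,m}'|.
\end{equation}

Condition on an atom $Q_*\in\cP_\ell$. On the convex hull of its range, $F_{n,m}'$ is constant up to a factor $1+o(1)$. Fix an offset $j\in\{0,\dots,M-1\}$ and put
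\[
s(n)=\lfloor\log|F_{n,0}'(z_{Q_*})|\rfloor-\ell-C_0-j .
\]
If the integer $C_0$ is large enough, then on this convex hull
\begin{equation}\label{size}
e^\ell\le e^{-s(n)}|F_{n,m}'|\ll e^{\ell+M}.
\end{equation}
By \eqref{admissible} we can choose an integer $p=O(\ell)$ such that, for $n\ge p$, we have $s(n)\ge3\ell$, and $s(n')\ge s(n)+4\ell$ whenever $n'\ge n+p$. The terms with $n<p$ change $\Lambda_N$ by $O(p/N)$, so from now on $p\le n\le N$. Let $Q_n$ be the atom of $\cP_{s(n)}$ containing the sample point.

\medskip
\noindent\textbf{Resonances.}
We call $n$ \emph{resonant} if
\[
he^{-s(n)}|F_{n,m}'(z_{Q_n})|\in\mathcal S_{Q_n}\quad\text{for some }0\le m<n\text{ and }1\le h\le N^{10}.
\]
This property is determined by $Q_n$.

Consider the union of the sets $s-\log h+\log\mathcal S_Q$, over $h\le N^{10}$ and $s\le Nd_N$, where $Q\in\cP_s$ contains the sample point. Let $\mathcal S$ be its $e^{-\ell}$-neighbourhood. Then $\mathcal S$ does not depend on $\varphi$ or $j$, and it is covered by $N^{O(1)}e^{\varepsilon\ell}$ intervals of length $e^{-\ell}$. If $n$ is resonant, then by \eqref{distortion} there is $m<n$ with
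\[
\log|(f_n-f_m)'(\alpha)|+\log|\varphi'(z)|\in\mathcal S .
\]
If $n$ and $n'$ are both resonant, we can eliminate $\varphi'(z)$ to get
\begin{equation}\label{two}
\log\left|\frac{(f_n-f_m)'(\alpha)}{(f_{n'}-f_{m'})'(\alpha)}\right|\in\mathcal S-\mathcal S .
\end{equation}
As a function of $\alpha$, the left hand side has derivative $(d_n-d_{n'})/\alpha+O(1)$. This is at least one when $n-n'\ge C_1$, for a suitable constant $C_1$. So the points of $[a,b]$ satisfying \eqref{two} for some such $n,n',m,m'$ can be covered by $e^{3\varepsilon\ell}$ intervals of length $e^{-\ell}$. Let $\cE$ be the union of these intervals. If $\alpha\notin\cE$, then at most $C_1$ indices are resonant.

\medskip
\noindent\textbf{Non-resonant indices.}
Suppose $n$ is not resonant. By \eqref{distortion} and \eqref{size}, on $Q_n$ the function $F_{n,m}$ is within $e^{-\ell}$ of its linear approximation at $z_{Q_n}$. The frequencies in the definition of resonance lie in $[e^\ell,e^{2\ell}]$. Therefore
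\[
\int e^{2\pi ihF_{n,m}}\,d\tau_{Q_n}\ll N^{-20}\qquad(1\le|h|\le N^{10},\ 0\le m<n).
\]
Let $G$ be a $1$-periodic function with $G\ll1$ and Lipschitz constant $O(N)$. Approximating $G$ by its Fej\'er mean of order $N^{10}$ gives
\[
\int G(F_{n,m})\,d\tau_{Q_n}=\tau_{Q_n}(\R)\int_0^1G+O(N^{-2}).
\]
Put $\bar\beta_n=\E(\beta_{s(n)}\mid Q_n)$. Using part (1) of Lemma \ref{flattening} we deduce, for each fixed $R$, that
\begin{align}
\E(G(x_n)\mid Q_n)&=\int_0^1G+O(\bar\beta_n+N^{-2}),\label{uniform}\\
\PP\bigl(\|x_n-x_m\|\le R/N\text{ for some }m\in(n-p,n)\mid Q_n\bigr)&\ll\bar\beta_n+p/N.\label{close}
\end{align}
In \eqref{close} the measure $\tau_{Q_n}'$ is the same for every $m$, so its mass is counted only once.

We now replace each $x_n$ by $F_{n,0}(z_Q)$, where $Q\in\cP_{s(n)+4\ell}$ contains the sample point. This moves $x_n$ by at most $e^{-2\ell}$, which affects neither \eqref{uniform} and \eqref{close} nor the conclusions. Both $x_n$ and $\beta_{s(n)}$ are then determined by $Q_{n'}$ whenever $n'\ge n+p$.

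\medskip
\noindent\textbf{Proof of (1).}
Put $I=\int\psi$ and
\[
H_n(y)=\prod_{p\le m\le n}\bigl(1-\psi_N(x_m-y)\bigr),\qquad V_n=\int_0^1H_n,
\]
\[
G_n(x)=N\int_0^1H_{n-p}(y)\psi_N(x-y)\,dy .
\]
The function $G_n$ is determined by $Q_n$. It takes values in $[0,I]$, it has Lipschitz constant $O(N)$, and its mean is $IV_{n-p}=IV_{n-1}+O(p/N)$. Moreover
\[
N(V_{n-1}-V_n)=N\int_0^1H_{n-1}(y)\psi_N(x_n-y)\,dy .
\]
This equals $G_n(x_n)$ outside the event in \eqref{close}, if $R$ is the diameter of the support of $\psi$. So the variables $Y_n=N(V_{n-1}-V_n)-IV_{n-1}$ satisfy $|Y_n|\le I$, and for non-resonant $n$
\[
\E(Y_n\mid Q_n)\ll\bar\beta_n+p/N .
\]

Along each residue class modulo $p$, both $Y_n-\E(Y_n\mid Q_n)$ and $\beta_{s(n)}-\bar\beta_n$ are bounded martingale differences. By the Azuma--Hoeffding inequality, a given partial sum along a class exceeds $N^{9/10}/p$ in modulus with probability at most $2\exp(-cN^{4/5}/p)$. So, outside an event of probability $\exp(-N^{1/2})$, this happens for no partial sum, class or offset. If also $\alpha\notin\cE$, then summing $Y_m/N$ gives
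\[
V_n=1-\frac IN\sum_{m<n}V_m+O\Bigl(\frac1N\sum_{m=p}^N\beta_{s(m)}+N^{-1/10}\Bigr)\qquad(n\le N).
\]
By the discrete Gronwall inequality, $V_N$ differs from $e^{-I}$ by an error of the same order.

This holds for every offset $j$. All the times counted by $\beta_{s(n)}$ lie within $3\ell$ of $d_n\log\alpha$, and each of them belongs to just one offset. As $LM\ge3\ell$, the average over $j$ of $N^{-1}\sum_n\beta_{s(n)}$ is at most $\beta$. This proves (1).

\medskip
\noindent\textbf{Proof of (2).}
Now $\bar\beta_n=0$. By \eqref{uniform}, a non-resonant $x_n$ lies in a given arc of length $1/N$ with conditional probability $O(1/N)$. So the probability that the arc contains $\ell$ non-resonant points from one residue class is at most $C^\ell/\ell!$. We sum over $N$ arcs and $p$ classes, and restore the resonant terms and those with $n<p$. Outside an event of probability $N^2C^\ell/\ell!$, if $\alpha\notin\cE$ then every arc of length $1/N$ contains $O(\ell^2)$ of the $N$ points.

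Take a test function $\psi_0$ equal to one on $[-1,1]$, and put $I_0=\int\psi_0$. Then $W(v)=\Lambda_N(v\psi_0,\alpha)$ is a polynomial in $v$ of degree $O(\ell^2)$. The proof of (1) is uniform over the functions $v\psi_0$, $0\le v\le1$. We apply it with $v\in N^{-1}\Z$, at a cost $(N+1)\exp(-N^{1/2})$ in probability. Since $|W'|\le I_0$ on $[0,1]$, we obtain
\[
W(v)=e^{-vI_0}+O(N^{-1/10})\qquad(0\le v\le1).
\]
Replace the exponential by its Taylor polynomial of degree $\ell$. Markov's inequality states that $\|P'\|_\infty\le2(\deg P)^2\|P\|_\infty$ for polynomials on $[0,1]$. Applying it $i$ times gives
\[
W^{(i)}(0)=(-I_0)^i+O(\ell^{4i}N^{-1/10})\qquad(i\le k).
\]
The number $|W^{(i)}(0)|$ is an upper bound for the $i$-th factorial moment of the count in (2). This proves (2). The exceptional events have total probability less than $\ell^{-\ell/2}$.
\end{proof}

It remains to control $\beta$. When $d_n$ grows faster than $n$, the times it involves form a sparse set. We treat them by a Fourier comparison of the kind used by Bourgain \cite{Bou} for polynomial ergodic averages. The windows of length $\ell$ remove every major arc except the one at zero.

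\begin{lemma}\label{sparse}
For every $\vartheta>0$ there are $\delta,c_1>0$ with the following property. Let $(X(t))_{t\in\R}$ be a measurable stationary process with values in $[0,1]$, let $\theta\in[\log a,\log b]$, and let $\ell=\lfloor N^{1/10}\rfloor$. The probability that both
\[
\sup_{T>0}\frac1T\int_0^TX\le\delta\qquad\text{and}\qquad\frac1{N\ell}\sum_{n\le N}\int_{|t-\theta d_n|\le4\ell}X(t)\,dt>\vartheta
\]
is $O(N^{-c_1})$, uniformly in $X$ and $\theta$.
\end{lemma}

\begin{proof}
Let $D$ be the degree of the polynomial $n\mapsto d_n$. The terms with $n\le\vartheta N/16$ contribute at most $\vartheta/2$. Choose a smooth compactly supported $\chi\ge1_{[-4,4]}$, and put
\[
K_y(t)=\frac1{Ny}\sum_{\vartheta N/16<n\le N}\chi\Bigl(\frac{t-\theta d_n}{y}\Bigr).
\]
The remaining terms contribute at most $\int XK_\ell$.

Take $y=N^{D-1/40}$. For large $N$, the function $K_y$ is supported in $[0,O(N^D)]$ and is $O_\vartheta(N^{-D})$. So for small $\delta$ the first condition implies $\int XK_y\le\vartheta/4$. On the other hand,
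\[
\widehat{K_\ell}(\xi)-\widehat{K_y}(\xi)=\bigl(\widehat\chi(\ell\xi)-\widehat\chi(y\xi)\bigr)\cdot\frac1N\sum_{\vartheta N/16<n\le N}e^{-2\pi i\xi\theta d_n}.
\]
The first factor is $O(N^{-1/80})$ if $|\xi|\le N^{-D+1/80}$ or $|\xi|\ge N^{-1/20}$. Between these values the second factor is $O(N^{-c})$ for some $c>0$. This follows from Weyl's inequality with a denominator comparable to $1/|\xi|$, or by summing a geometric series if $D=1$. The spectral theorem now gives
\[
\E\Bigl|\int X(K_\ell-K_y)\Bigr|^2\le\|\widehat{K_\ell}-\widehat{K_y}\|_\infty^2\ll N^{-c_1},
\]
and the lemma follows from Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $h>0$ be the entropy of $\nu$. By bounded distortion there is $A$ such that $|\varphi_u''|\le A|\varphi_u'|$ for all words $u$. Choose $c>0$ such that $|\varphi_u'|\ge e^{-\ell}$ whenever $|u|\le2c\ell$. Put $\varepsilon=\min(ch/10,1/2)$, and take $\kappa$ and $M_0$ from Lemma \ref{flattening}. Fix a test function $\psi$ and $\vartheta>0$, and take $\delta$ and $c_1$ from Lemma \ref{sparse}.

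\medskip
\noindent\textbf{The partitions.}
Let $\bar\nu$ be the natural extension of $\nu$ to $\mathcal A^\Z$. For $\eta\in\mathcal A^\Z$ put $z=\pi(\eta_1\eta_2\cdots)$. Let $\cP_t$ be the partition according to the shortest word $\eta_1\cdots\eta_i$ for which $\varphi_{\eta_1\cdots\eta_i}([a,b])$ has length at most $e^{-t}$, and denote the length of this word by $i(t)$. These intervals have disjoint interiors and length $\asymp e^{-t}$. So an interval of length $3e^{-t}$ meets at most $C_2$ of them, for some constant $C_2$.

We use Proposition \ref{main prop} conditionally on the past $(\eta_i)_{i\le0}$. Its constructions involve finitely many atoms and can be carried out measurably in the past. Thus $\cE$ is a measurable function of $\eta$.

By Birkhoff's theorem for the information function, the conditional probability of $\eta_1\cdots\eta_i$ given the past is almost surely $e^{-hi+o(i)}$. So the conditional law of the future is almost surely non-atomic. Let $E_i$ be the set of $\eta$ for which some word of length $i$ has conditional probability greater than $\kappa/C_2$ given the past. Then $\bar\nu(E_i)\to0$. We put $E=E_{i_0}$, where $i_0$ is chosen below, and take $M\ge M_0$ so large that $i(t+M)\ge i(t)+i_0$ always. Then
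\begin{equation}\label{visit}
t\text{ is concentrated}\quad\Longrightarrow\quad\sigma^{i(t)}\eta\in E .
\end{equation}

Consider the suspension flow over $\bar\nu$ with roof function $\rho(\eta)=-\log|\varphi_{\eta_1}'(\pi(\eta_2\eta_3\cdots))|$, which is bounded between two positive constants. Start the flow at $(\eta,v)$, with $v$ uniform in $[0,\rho(\eta))$. Let $X(t)$ be the indicator of the event that it lies above $E$ at time $t$. The law of $(\eta,v)$ has bounded density with respect to the invariant probability measure of the flow, under which $X$ is stationary.

Call $(\eta,v)$ \emph{good} if $\int_0^TX\le\delta T$ for all $T>0$. By the maximal ergodic theorem we can choose $i_0$ so that this has probability at least $1/2$.

By bounded distortion, the Birkhoff sum of $\rho$ of length $i(t)$ is $t+O(1)$. So by \eqref{visit}, each concentrated time lies within $O(1)$ of an interval of length $\gg1$ on which $X=1$. Consequently, for large $N$,
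\begin{equation}\label{beta}
\beta\ll\frac1{N\ell}\sum_{n\le N}\int_{|t-\theta d_n|\le4\ell}X(t)\,dt\qquad\text{whenever }|\theta-\log\alpha|\le1/d_N .
\end{equation}
The implied constant does not depend on $\vartheta$.

\medskip
\noindent\textbf{Removing the initial digits.}
Let $\ell=\lfloor N^{1/10}\rfloor$, and let $q$ be an integer in $[c\ell,2c\ell]$. Let $\omega$ have law $\nu$, and put $\alpha=\pi(\omega)$ and $u=\omega_1\cdots\omega_q$. Extend $\sigma^q\omega$ to a sequence $\eta$ with law $\bar\nu$, and choose $v$ as above. We do this so that $(\eta,v)$ is conditionally independent of $\omega$ given $\sigma^q\omega$. Then $\alpha=\varphi_u(z)$.

Let $u'$ be the prefix of $\omega$ of length $q'=\lceil C_3\log N\rceil<q$. Here $C_3$ is chosen so that $u'$ determines $\log\alpha$ to within $1/d_N$. We write $\nu(u\mid\sigma^q\omega)$ for the conditional probability of the prefix given the remaining letters. Let $\Omega_N$ be the set of $\omega$ such that:
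\begin{enumerate}
\item[(a)] $\nu(u\mid\sigma^q\omega)\le e^{-hq/2}$ for every $q\in[c\ell,2c\ell]$;
\item[(b)] $\nu(u'\mid\sigma^{q'}\omega)\le N^{c_1/2}\nu([u'])$;
\item[(c)] the average over $q\in[c\ell,2c\ell]$ of $\PP((\eta,v)\text{ is good}\mid\sigma^q\omega)$ is at least $1/3$.
\end{enumerate}
Almost every $\omega$ lies in $\Omega_N$ for all large $N$. For (a) and (c) this is Birkhoff's theorem. For (b), both probabilities are $e^{-hq'+o(q')}$, by Birkhoff's theorem and the Shannon--McMillan--Breiman theorem.

Fix $q$. We bound the probabilities of three events.

First, there are $e^{O(\ell)}$ words of length $q$. So the probability that $\eta$ lies in the exceptional event of Proposition \ref{main prop} for at least one of the corresponding maps is at most $e^{O(\ell)}\ell^{-\ell/2}$.

Second, $\cE$ is determined by $\eta$, and it meets $O(e^{3\varepsilon\ell})$ of the intervals $\varphi_u([a,b])$ with $|u|=q$. By (a) and conditional independence,
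\[
\PP(\omega\in\Omega_N,\ \alpha\in\cE)\ll e^{3\varepsilon\ell-ch\ell/2}\le e^{-2\varepsilon\ell}.
\]

Third, $(\eta,v)$ is conditionally independent of $u'$ given $\sigma^{q'}\omega$. So by (b), the joint law of $u'$ and $(\eta,v)$ on $\Omega_N$ is at most $N^{c_1/2}$ times the product of their laws. Apply Lemma \ref{sparse} for each value of $u'$, with $\theta$ determined by $u'$, and use \eqref{beta}. This gives
\[
\PP(\omega\in\Omega_N,\ (\eta,v)\text{ is good},\ \beta>C\vartheta)\ll N^{-c_1/2}.
\]

Let $B_N$ be the set of $\omega\in\Omega_N$ with $|\Lambda_N(\psi,\alpha)-\exp(-\int\psi)|>C'\vartheta$, where $C'$ is a sufficiently large constant independent of $\vartheta$. The three bounds and Proposition \ref{main prop} show that
\[
\PP(\omega\in B_N,\ (\eta,v)\text{ is good})\ll N^{-c_1/2}.
\]
Averaging over $q$ and using (c), we obtain $\nu(B_N)\ll N^{-c_1/2}$.

We apply the Borel--Cantelli lemma along $N_j=j^{\lceil4/c_1\rceil}$. Since $N_{j+1}/N_j\to1$, we conclude that almost surely
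\[
\limsup_{N\to\infty}\Bigl|\Lambda_N(\psi,\alpha)-\exp\Bigl(-\int\psi\Bigr)\Bigr|\le C'\vartheta .
\]
Letting $\vartheta\to0$, and letting $\psi$ run through a countable dense family, proves the first assertion.

\medskip
\noindent\textbf{Correlations.}
Under the additional hypothesis, every word of length $i$ has conditional probability at most $\lambda^i$ given the past. So $E$ is null for large $i_0$, and no atom is concentrated. Take $\ell=\lceil\log^2N\rceil$ and $q=\lceil c\ell\rceil$, and define $\Omega_N$ by (a) alone. Only the first two events need to be considered, and their probabilities are summable in $N$.

Hence, almost surely, part (2) of Proposition \ref{main prop} holds for each $k$ and all large $N$. By translation invariance in $y$, the number of points of our process in any bounded interval then has bounded moments of all orders. Together with convergence in distribution, this gives convergence of the factorial moment measures.
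\end{proof}

\section{Proof of Theorem \ref{translates}}

It suffices to consider those $t$ for which $t+\operatorname{supp}\mu$ lies in a fixed interval $[a,b]\subset(1,\infty)$. Fix $\varepsilon\in(0,1)$ and let $z$ have law $\mu$.

Christ's construction of dyadic cubes \cite[Theorem 11]{Chr} gives refining finite partitions $\cP_i$ of $\operatorname{supp}\mu$, up to a null set, in which each atom has diameter at most $e^{-i}$ and contains a ball of $\operatorname{supp}\mu$ of radius $\gg e^{-i}$. By Ahlfors regularity, an interval of length $3e^{-i-M}$ has conditional probability $O(e^{-sM})$ given such an atom. So for large $M$ no atom is concentrated.

Apply Proposition \ref{main prop} with $\ell=\lceil\log^2N\rceil$ and $\varphi(z)=z+t$. The set $\cE=\cE_N(z)$ constructed in its proof does not depend on $t$, $\psi$ or $k$. Put
\[
Z_N=\bigl\{t:\mu(\{z:z+t\in\cE_N(z)\})>N^{-2}\bigr\}.
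\]
For each $z$, an $e^{-\ell}$-separated set contains $O(e^{3\varepsilon\ell})$ points $t$ with $z+t\in\cE_N(z)$. Integrating over $z$ shows that $Z_N$ can be covered by $O(N^2e^{3\varepsilon\ell})$ intervals of length $e^{-\ell}$. Since $\ell\ge\log^2N$, the set $\limsup_NZ_N$ has Hausdorff dimension at most $3\varepsilon$.

Suppose that $t\notin\limsup_NZ_N$. By the Borel--Cantelli lemma, for each $\psi$ and $k$ and for $\mu$ almost every $z$, both conclusions of Proposition \ref{main prop} hold for all large $N$, with $\beta=0$. As in the proof of Theorem \ref{Main}, it follows that $(f_n(z+t))_{n=1}^\infty$ has Poissonian correlations of all orders for $\mu$ almost every $z$. The set of $t$ for which this fails therefore has dimension at most $3\varepsilon$. Since $\varepsilon$ was arbitrary, it has dimension zero. \qed

\end{document}
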